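# Differential jumps and finite F-representation type: del Pezzo surfaces and a conjecture of Smith and Van den Bergh

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every characteristic $p>0$, no homogeneous coordinate ring of a smooth del Pezzo surface of degree at most four has finite F-representation type (FFRT). This includes the Fermat cubic surface. We also prove that simplicity of the ring of differential operators forces FFRT, and that FFRT descends to strongly F-regular pure subrings. It follows that the Smith–Van den Bergh conjecture on differential operators of direct summands holds for F-split rings. We show that the conjecture fails in general, in every characteristic. The method is to count differential jumps.

## 1. Introduction

Commutative rings are Noetherian and, except in §5.3, F-finite of characteristic $p$. We write $q=p^e$. For an object $N$ of an additive category, $\operatorname{add}N$ is the class of direct summands of finite sums of copies of $N$.

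A ring $R$ has **FFRT** if there is a finitely generated module $N$ with $F^e_*R\in\operatorname{add}N$ for all $e$. For complete local and graded rings this is the notion of Smith and Van den Bergh [SV]. A projective variety $Y$ has **global FFRT** if there is a coherent sheaf $N$ with $F^e_*\mathcal O_Y\in\operatorname{add}N$ for all $e$. Equivalently, the sheaves $F^e_*\mathcal O_Y$ have finitely many indecomposable summands up to isomorphism.

The ring of differential operators is
$$D_R=\bigcup_e D_R^{(e)},\qquad D_R^{(e)}=\operatorname{End}_R(F^e_*R).$$
It equals $D_{R/k}$ for every perfect subfield $k\subseteq R$ [SV, §2.5].

### 1.1. Del Pezzo surfaces

Del Pezzo surfaces of degree at least six are toric. They have global FFRT, and their section rings have FFRT [Th, SV]. In degree five, Hara proved global FFRT [Ha2], and Mallory proved FFRT for the anticanonical ring when $p>2$ [M1].

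The case of degree at most four is recorded as open in [M2, §1], which singles out
$$k[x,y,z,w]/(x^3+y^3+z^3+w^3).$$
In these degrees it was known that $F^e_*\mathcal O$ is not tilting [M3]. Over $\mathbb C$, it was known that the coordinate rings are not direct summands of regular rings [M1].

The obstruction to FFRT used in [M2] is the absence of differential operators of negative degree, so it cannot apply to strongly F-regular rings. Some strongly F-regular rings without FFRT were known by other means [SiSw, TT].

**Theorem A.** *Let $k$ be an algebraically closed field of characteristic $p>0$, and let $X$ be a smooth del Pezzo surface of degree four over $k$. Let $\mu:Y\to X$ be a morphism of projective varieties with $\mu_*\mathcal O_Y=\mathcal O_X$. Then:*

1. *$Y$ does not have global FFRT.*
2. *No finitely generated $\mathbb N$-graded algebra $R$ with $R_0=k$ and $\operatorname{Proj}R\cong Y$ has FFRT.*

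Every del Pezzo surface of degree at most four is such a $Y$. Thus **a smooth del Pezzo surface has global FFRT if and only if its degree is at least five**. For $p>2$, the same classification holds for FFRT of its anticanonical ring.

### 1.2. Simplicity of $D_R$

Smith and Van den Bergh introduced FFRT to attack the following statement.

**Conjecture** [SV, Conjecture 1.2]. *Let $R\subseteq S$ be algebras over a field $k$, with $R$ a direct summand of $S$ as an $R$-module. If $D_{S/k}$ is a simple ring, then so is $D_{R/k}$.*

They proved it for graded summands of polynomial rings over perfect fields of characteristic $p$. Their proof has two steps.

- A complete local or graded strongly F-regular ring with FFRT has simple $D_R$ [SV, Theorem 4.2.1].
- FFRT descends along split extensions that are module-finite or graded [SV, Propositions 3.1.4 and 3.1.6].

We prove the converse of the first step. For strongly F-regular subrings, we remove the finiteness and grading hypotheses from the second.

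**Theorem B.** *Let $R$ be a domain. If $D_R$ is simple, then $R$ has FFRT. If $R$ is F-split, then $D_R$ is simple if and only if $R$ is strongly F-regular and has FFRT.*

**Theorem C.** *Let $R\to S$ be a pure ring map, with $R$ a strongly F-regular domain. If $S$ has FFRT, then so does $R$. In particular, every F-finite pure subring $R$ of an F-finite regular domain has FFRT, and $D_R$ is simple.*

**Theorem D.**

1. *Let $R\subseteq S$ be a split extension of F-finite domains with $D_S$ simple. If $R$ is F-split, for example if $S$ is, then $D_R$ is simple.*
2. *Over every algebraically closed field, the conjecture has a counterexample consisting of finitely generated domains. In positive characteristic, both can be taken normal.*

**Corollary E.** *Let $R$ be the homogeneous coordinate ring of a smooth cubic surface over an algebraically closed field of characteristic $p$. Then $R$ does not have FFRT, $D_R$ is not simple, and $R$ is not a pure subring of an F-finite regular domain.*

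The corollary follows at once from Theorems A, B and C. For $p>5$ these cubic cones are strongly F-regular [Ha1]. So strong F-regularity does not imply simplicity of $D_R$, even for isolated hypersurface singularities.

To our knowledge these statements are new, apart from the cases credited above. We do not settle the question of Levasseur and Stafford [LS] on invariants of reductive groups in characteristic zero. The rings $S$ in our counterexamples are singular.

### 1.3. Method

Jeffries, Núñez-Betancourt and Quinlan-Gallego [JNQ] study *differential jumps*, the strict inclusions in the chain
$$D_R^{(e)}\cdot\mathfrak a^n\supseteq D_R^{(e)}\cdot\mathfrak a^{n+1}.$$
They bound the number of jumps with $n=O(q)$, uniformly in $e$. They do so by transporting the chain to finitely many fixed modules, or to a split extension [JNQ, Theorems 6.4 and 6.7].

We apply their idea to arbitrary chains stable under $\operatorname{End}(F^e_*\mathcal O)$, and use the bound as a test for FFRT. For Theorem A we construct unboundedly many jumps. For Theorem C we prove a uniform bound and deduce FFRT from it. Theorem B uses their device of moving operators between levels by composing with Frobenius and a Cartier map [JNQ, §3].

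## 2. Counting jumps

Let $H$ be an additive functor from an additive category to abelian groups. Write $\ell_H(M)$ for the length of $H(M)$ as a module over $\operatorname{End}(M)$. The following lemma abstracts the counting argument of [JNQ].

**Lemma 2.1.** *If $P\in\operatorname{add}N$, then $\ell_H(P)\le\ell_H(N)$.*

*Proof.* For an $\operatorname{End}(P)$-submodule $W\subseteq H(P)$, put
$$W'=\sum_{v:P\to N}H(v)W.$$
This is an $\operatorname{End}(N)$-submodule of $H(N)$, and
$$\sum_{u:N\to P}H(u)W'=W.$$
The inclusion $\subseteq$ holds because $uv\in\operatorname{End}(P)$. The inclusion $\supseteq$ holds because $\mathrm{id}_P$ is a finite sum of composites $uv$. Thus $W\mapsto W'$ is injective and preserves inclusions. ∎

For finitely generated modules, $P\in\operatorname{add}N$ if and only if the composition map
$$\operatorname{Hom}(N,P)\otimes\operatorname{Hom}(P,N)\longrightarrow\operatorname{End}(P)\tag{2.1}$$
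is surjective. Its cokernel is finitely generated and commutes with flat base change. So the condition holds on an open subset of $\operatorname{Spec}R$, and it can be tested after localization and completion. These operations also commute with $F^e_*$.

For a local ring $(A,\mathfrak m)$, let $\lambda_e(A)$ be the length of $A/\mathfrak m^{[q]}$ as a $D_A^{(e)}$-module. It is the largest number of jumps in a chain of $D_A^{(e)}$-stable ideals containing $\mathfrak m^{[q]}$.

**Proposition 2.2.** *For an F-split ring $R$, the following are equivalent.*

(a) *$R$ has FFRT.*

(b) *$\sup_e\lambda_e(\widehat{R_\mathfrak m})<\infty$ for every maximal ideal $\mathfrak m$.*

(c) *$F^{e+1}_*R\in\operatorname{add}F^e_*R$ for some $e$.*

*For any ring $R$, condition (c) implies (a), and gives $F^n_*R\in\operatorname{add}F^e_*R$ for all $n\ge e$.*

*Proof.* Applying $F_*$ repeatedly to (c) gives $F^n_*R\in\operatorname{add}F^e_*R$ for $n\ge e$. Then (a) holds with $N=\bigoplus_{i\le e}F^i_*R$.

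For (a)⇒(b), complete and apply Lemma 2.1 to $H(M)=M/\mathfrak mM$.

Assume (b), and put $A=\widehat{R_\mathfrak m}$ and $P=F^e_*A$. The ring $\operatorname{End}(P)$ is semiperfect. Its simple modules correspond to the isomorphism classes of indecomposable summands of $P$. If $\epsilon$ is a primitive idempotent, then $\epsilon(P/\mathfrak mP)\ne0$ by Nakayama's lemma. Hence every simple module is a composition factor of $P/\mathfrak mP$. So $P$ has at most $\lambda_e(A)$ isomorphism classes of indecomposable summands.

Since $A$ is F-split, these sets of classes increase with $e$. By (b) they stabilize, so (c) holds at $\mathfrak m$ for large $e$. The open sets on which (c) holds increase with $e$ and cover $\operatorname{Spec}R$. By quasi-compactness, one of them is all of $\operatorname{Spec}R$. ∎

## 3. Quartic del Pezzo surfaces

Let $X$ be a smooth del Pezzo surface of degree four over an algebraically closed field $k$. It is the blow-up of $\mathbb P^1\times\mathbb P^1$ at four points $P_j=(x_j,y_j)$, $0\le j\le3$. No two of them lie on a ruling, and no curve of bidegree $(1,1)$ contains all four. Choose coordinates so that they lie in the affine plane and $P_0=(0,0)$.

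Let $E_j$ be the exceptional curves, and put $E=E_0$. Let $A_1$ and $A_2$ be the pullbacks of $\{x=\infty\}$ and $\{y=\infty\}$. Then
$$K=\operatorname{div}(dx\wedge dy)=-2A_1-2A_2+\textstyle\sum_jE_j.$$

We prove a quantitative form of Theorem A.

**Theorem 3.1.** *For $e\ge3$, the length of $\operatorname{Ext}^1(\mathcal O(-E),F^e_*\mathcal O_X)$ over $\operatorname{End}(F^e_*\mathcal O_X)$ is at least $\lfloor e/2\rfloor-2$.*

The proof uses two towers of vector bundles. Each application of Frobenius lets us lift a map one step higher in the first tower. The resulting maps force jumps in a filtration defined by the second tower.

### 3.1. Conic classes

Call a sheaf *acyclic* if all its cohomology groups vanish, including $H^0$. The functor $F_*$ preserves acyclic vector bundles.

A *conic class* is a divisor $G$ with $G^2=0$ and $-K\cdot G=2$. It is standard that $\mathcal O(G)=\pi^*\mathcal O(1)$ for a conic bundle $\pi:X\to\mathbb P^1$ with $R\pi_*\mathcal O_X=\mathcal O_{\mathbb P^1}$. Thus $\mathcal O(-G)$ is acyclic, and $H^1(\mathcal O(nG))=0$ for $n\ge0$.

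The divisors $A_1$ and $A_2$ are conic classes. If $G$ is a conic class, then so is $G':=-K-G$, and $G\cdot G'=2$.

Suppose that $K\cdot Z=0$ and $Z^2<0$. Since $-K$ is ample, neither $Z$ nor $K-Z$ is effective. Riemann–Roch then gives $h^0(Z)=h^2(Z)=0$ and $h^1(Z)=-1-Z^2/2$. In particular,
$$h^0(G-G')=h^2(G-G')=0,\qquad h^1(G-G')=1,\tag{3.1}$$
$$\mathcal O(A_2-A_1)\text{ and }\mathcal O(A_2-A_1')\text{ are acyclic.}\tag{3.2}$$

Put
$$\Gamma_G(M)=H^0(M(G))=\operatorname{Hom}(\mathcal O(-G),M).$$
By the projection formula, $\Gamma_G(F^e_*M)=H^0(M(qG))$.

**Lemma 3.2.** *Let $M$ be an acyclic vector bundle and $G$ a conic class.*

(a) *Multiplication $\Gamma_G(M)\otimes_kH^0(\mathcal O((p-1)G))\to H^0(M(pG))$ is bijective.*

(b) *There is an isomorphism $\operatorname{Ext}^1(M,\mathcal O(-G'))^*\cong\Gamma_G(M)$, natural in $M$.*

*Proof.* (a) By the Leray spectral sequence, $\pi_*M$ is acyclic on $\mathbb P^1$. So it is a sum of copies of $\mathcal O(-1)$, for which the assertion is clear.

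(b) Serre duality identifies the left side with $H^1(M(-G))$. The pencil $|G|$ gives an exact sequence
$$0\to M(-G)\to M^{\oplus2}\to M(G)\to0.$$
Its connecting map $H^0(M(G))\to H^1(M(-G))$ is bijective. ∎

### 3.2. The two towers

**Lemma 3.3.** *Fix $A\in\{A_1,A_2\}$. Put $G_n=A$ for odd $n$ and $G_n=A'$ for even $n$. There are acyclic bundles $W_n$ of rank $n$, with $W_1=\mathcal O(-E)$, and nonsplit sequences*
$$0\to\mathcal O(-G_{n+1})\to W_{n+1}\xrightarrow{\,r_n\,}W_n\to0\tag{3.3}$$
*with the following properties.*

(a) *The bundle $W_n(G_n)$ has one-dimensional $H^0$ and no higher cohomology. The bundle $W_n(G_{n+1})$ is acyclic.*

(b) *If $M$ is an acyclic bundle and $g:M\to W_n$ satisfies $\Gamma_{G_n}(g)=0$, then $g$ lifts through $r_n$.*

*Proof.* The bundle $\mathcal O(-E)$ is acyclic. The class $A-E$ is that of a $(-1)$-curve, which gives the first assertion of (a) for $n=1$. Since $A'\cdot E=1$, the curve $E$ is a section of the conic bundle defined by $A'$. So $H^*(\mathcal O(A'))\to H^*(\mathcal O_E(A'))$ is bijective, and $\mathcal O(A'-E)$ is acyclic.

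Suppose that $W_n$ is acyclic and satisfies (a). Write $G=G_n$, so that $G'=G_{n+1}$. By Lemma 3.2(b), the space $\operatorname{Ext}^1(W_n,\mathcal O(-G'))$ is one-dimensional. Let a generator $\xi$ define (3.3). Then $W_{n+1}$ is acyclic.

The obstruction to lifting $g$ is $g^*\xi$. By Lemma 3.2(b), the map $g^*$ is dual to $\Gamma_G(g)$. This proves (b).

Twisting (3.3) by $G'$ gives $H^*(W_{n+1}(G'))=H^*(\mathcal O_X)$. Next, $r_n^*\xi=0$, so $\Gamma_G(r_n)=0$ by duality. Hence the connecting map
$$H^0(W_n(G))\to H^1(\mathcal O(G-G'))$$
is injective. By (3.1) it is bijective, and $W_{n+1}(G)$ is acyclic. This proves (a) for $n+1$. ∎

Write $U_n$ for the tower with $A=A_1$, and $V_n$ for the tower with $A=A_2$.

These bundles are modelled on line bundles on the weighted projective line in the derived category of $X$ [GL, Ku]. We do not use that description. The next proof follows Atiyah's construction of stable bundles on an elliptic curve [At].

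**Lemma 3.4.** *If $m<n$, then $\operatorname{Hom}(V_m,U_n)=0$.*

*Proof.* Let $C\in|-K|$ be a smooth curve. For either tower, let $\overline W_n$ be $W_n|_C$ twisted by a fixed line bundle of degree two. Then $\overline W_n$ has degree one, and (3.3) gives
$$0\to\mathcal L\to\overline W_{n+1}\to\overline W_n\to0,\qquad\deg\mathcal L=0.$$
This sequence does not split. Indeed, the kernel of restriction to $C$ on $\operatorname{Ext}^1(W_n,\mathcal O(-G_{n+1}))$ is a quotient of
$$H^1(W_n^\vee(K-G_{n+1}))\cong H^1(W_n(G_{n+1}))^*=0.$$

We claim that every proper subsheaf of $\overline W_n$ has degree at most zero. This is clear for $n=1$. Let $Q\subseteq\overline W_{n+1}$ have positive degree. Since $\deg(Q\cap\mathcal L)\le0$, the image of $Q$ in $\overline W_n$ has positive degree. By induction, that image is all of $\overline W_n$. Hence $\deg(Q\cap\mathcal L)=0$, so $Q\cap\mathcal L$ is $0$ or $\mathcal L$. The first case would split the sequence. Thus $Q=\overline W_{n+1}$, proving the claim.

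The kernel of a nonzero map $\overline V_m\to\overline U_n$ therefore has degree at most zero. Its image then has positive degree, so the map is surjective. This is impossible for $m<n$.

So every map $V_m\to U_n$ vanishes on every smooth member of $|-K|$. Since $-K$ is very ample, these curves cover a dense subset of $X$. ∎

### 3.3. Two Cartier maps

**Lemma 3.5.** *There are maps*
$$\psi:F_*\mathcal O(-E)\to\mathcal O(-E),\qquad g_1:F^3_*\mathcal O_X\to\mathcal O(-E)$$
*such that $\Gamma_{A_1}(\psi)=0$, $\ \Gamma_{A_2}(\psi)\ne0$ and $\Gamma_{A_2}(g_1)\ne0$.*

*Proof.* Trivialize rational 2-forms by $dx\wedge dy$. The trace $F^e_*\omega_X\to\omega_X$ is then the $p^{-e}$-linear map $\kappa$ given by
$$\kappa(x^ay^b)=x^{(a+1)/q-1}\,y^{(b+1)/q-1}$$
when both exponents are integers, and by $\kappa(x^ay^b)=0$ otherwise [BK, §1.3]. By the projection formula, each $f\in H^0(\mathcal O((1-q)K+qD_2-D_1))$ defines a map
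$$\kappa_f:F^e_*\mathcal O(D_1)\to\mathcal O(D_2),\qquad u\mapsto\kappa(fu).$$

Put $L=-K-E$. Then $H^0(L)$ consists of the polynomials of bidegree at most $(2,2)$ that vanish at $P_1,P_2,P_3$ and vanish to order at least two at $P_0$. We use two cases.

- Each $f\in H^0((q-1)L)$ gives a map $F^e_*\mathcal O(-E)\to\mathcal O(-E)$.
- Each $f\in H^0((q-1)L-E)$ gives a map $F^e_*\mathcal O_X\to\mathcal O(-E)$.

Write $[y^{q-1}]f\in k[x]$ for the coefficient of $y^{q-1}$, and similarly $[x^{q-1}]f\in k[y]$. We claim that in both cases
$$[y^{q-1}]f=0\ \Longrightarrow\ \Gamma_{A_1}(\kappa_f)=0,\tag{3.4}$$
$$[x^{q-1}]f\ne0\ \Longrightarrow\ \Gamma_{A_2}(\kappa_f)\ne0.\tag{3.5}$$

For (3.4), the source and target of $\Gamma_{A_1}(\kappa_f)$ lie in $k[x]$. For $u\in k[x]$, the part of $\kappa(fu)$ of degree zero in $y$ comes only from $[y^{q-1}]f$.

For (3.5), suppose that $x^{q-1}y^b$ occurs in $f$. The bidegree of $f$ and its order at $P_0$ give $q-1\le b\le2q-2$. So $u=y^{2q-1-b}$ lies in $H^0(qA_2-E)$. The monomial $y$ occurs in $\kappa(fu)$, which is therefore nonzero.

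For $j=1,2,3$, let $c_j$ define a curve of bidegree $(1,1)$ through the three points other than $P_j$. By the position of the points, $c_j$ is irreducible and $c_j(P_j)\ne0$.

*Construction of $\psi$.* Consider the two elements
$$h_1=\big((x-x_1)y\big)\cdot c_1,\qquad h_2=c_2\cdot c_3$$
of $H^0(L)$. Each is written as a product of two factors of bidegree $(1,1)$. Since $\binom{p-1}{i}\equiv(-1)^i \pmod p$, we have the identity
$$[t^{p-1}]\big((at+b)(ct+d)\big)^{p-1}=\sum_{i=0}^{p-1}(ad)^i(bc)^{p-1-i}=(ad-bc)^{p-1}.\tag{3.6}$$
So it suffices to compute the resultants of the two pairs of factors.

For $h_1$, the resultant with respect to $y$ is $(x-x_1)\,c_1(x,0)$. This is a nonzero constant times $x(x-x_1)$. For $h_2$, the resultant is nonzero, because $c_2$ and $c_3$ are irreducible and not proportional. It has degree at most two and vanishes at $0$ and at $x_1$. After rescaling $c_2$, the two resultants are equal. By (3.6), the polynomial
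$$f=h_1^{p-1}-h_2^{p-1}$$
satisfies $[y^{p-1}]f=0$.

Now take resultants with respect to $x$ and evaluate at $y=y_1$. For $h_1$ the value is $y_1c_1(P_1)\ne0$. For $h_2$ the value is zero, since $c_2$ and $c_3$ both vanish at $P_1$. Hence $[x^{p-1}]f\ne0$. Take $\psi=\kappa_f$ with $e=1$.

*Construction of $g_1$.* Let $q=p^3$ and $h=xy\,c_1c_2c_3\in H^0(2L-E)$. Choose $b\in k\setminus\{y_0,\dots,y_3\}$ with $h(x,b)\ne0$.

Substituting $y=b$ maps $H^0(L)$ to $k[x]_{\le2}$. The kernel is isomorphic to $H^0(L-A_2)=H^0(A_2'-E)$, which is zero. Since $\dim H^0(L)\ge9-6=3$, the map is bijective. Taking products, we see that $H^0((q-3)L)$ maps onto $k[x]_{\le2q-6}$.

Let $x^a$ be a monomial occurring in $h(x,b)$, so $0\le a\le4$. Since $q\ge5$, there is $h'\in H^0((q-3)L)$ with $h'(x,b)=x^{q-1-a}$. Then $f=hh'$ lies in $H^0((q-1)L-E)$ and satisfies $[x^{q-1}]f\ne0$. Take $g_1=\kappa_f$. ∎

### 3.4. Lifting along the first tower

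**Proposition 3.6.** *For every $n\ge1$ there is a map $g_n:F^{n+2}_*\mathcal O_X\to U_n$ with $\Gamma_{A_2}(g_n)\ne0$.*

*Proof.* Here $G_n$ and $r_n$ refer to the tower $U_n$. By (3.2), each $\Gamma_{A_2}(r_n)$ is bijective. So $\Gamma_{A_2}(U_n)\cong H^0(A_2-E)$ is one-dimensional.

Call a map $g$ *good* if $\Gamma_{A_2}(g)$ is surjective. The maps $r_n$, $\psi$ and $g_1$ are good. Composites of good maps are good, and so is any lift of a good map through $r_n$.

Moreover, if $g:M\to U_n$ is good, then $F_*g$ is good. Indeed, by Lemma 3.2(a), $H^0(U_n(pA_2))$ is spanned by products of sections of $U_n(A_2)$ and of $\mathcal O((p-1)A_2)$. Each such product lifts to $M(pA_2)$.

We now construct good maps
$$\psi_n:F_*U_n\to U_{n+1}.$$
Since $\Gamma_{A_1}(\psi)=0$, Lemma 3.3(b) lifts $\psi$ to a good map $\psi_1$. Given $\psi_n$, consider the good composite
$$F_*U_{n+1}\xrightarrow{F_*r_n}F_*U_n\xrightarrow{\ \psi_n\ }U_{n+1}.$$
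Lemmas 3.3(a) and 3.2(a) give $\Gamma_{G_{n+1}}(F_*U_n)=0$. So $\Gamma_{G_{n+1}}$ kills the composite. Its source is acyclic, so Lemma 3.3(b) lifts it to a good map $\psi_{n+1}:F_*U_{n+1}\to U_{n+2}$.

Finally, put $g_{n+1}=\psi_n\circ F_*g_n$. All these maps are good. ∎

### 3.5. Proofs of Theorems 3.1 and A

*Proof of Theorem 3.1.* Put $M=F^e_*\mathcal O_X$ and $n=e-2$. By Proposition 3.6, there is a map $s:\mathcal O(-A_2)\to M$ with $g_ns\ne0$.

Now let $G_m$ refer to the tower $V_m$. Since $H^1(M(G_{m+1}))=H^1(\mathcal O(qG_{m+1}))=0$, sequence (3.3) gives an exact sequence
$$\operatorname{Hom}(V_{m+1},M)\to\Gamma_{G_{m+1}}(M)\to\operatorname{Ext}^1(V_m,M)\xrightarrow{t_m}\operatorname{Ext}^1(V_{m+1},M)\to0.$$
Define
$$J_m=\ker\big(\operatorname{Ext}^1(V_1,M)\to\operatorname{Ext}^1(V_m,M)\big).$$
These form an increasing chain of $\operatorname{End}(M)$-submodules. All the maps $t_m$ are surjective, so $J_{m+1}/J_m\cong\ker t_m$.

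Let $m$ be even with $2\le m\le n-2$. Then $G_{m+1}=A_2$. If $s$ extended to $V_{m+1}$, composing with $g_n$ would give a nonzero map $V_{m+1}\to U_n$. This contradicts Lemma 3.4. So $\ker t_m\ne0$, and the chain jumps at $m$. This gives at least $\lfloor n/2\rfloor-1=\lfloor e/2\rfloor-2$ jumps. ∎

*Proof of Theorem A.* (1) Suppose that $F^e_*\mathcal O_Y\in\operatorname{add}N$ for all $e$. Then
$$F^e_*\mathcal O_X=\mu_*F^e_*\mathcal O_Y\in\operatorname{add}\mu_*N.$$
Apply Lemma 2.1 to $H=\operatorname{Ext}^1(\mathcal O(-E),-)$. It gives
$$\ell_H(F^e_*\mathcal O_X)\le\dim_kH(\mu_*N)<\infty$$
for all $e$. This contradicts Theorem 3.1.

(2) Let $M_e=\bigoplus_nR_{nq}$, with $R_{nq}$ placed in degree $n$. This is a graded summand of $F^e_*R$, and its associated sheaf is $F^e_*\mathcal O_Y$.

Let $c$ be the sum of the degrees of a finite set of homogeneous algebra generators of $R$. The monomials with all exponents less than $q$ generate $F^e_*R$. So $M_e$ is generated in degrees between $0$ and $c$.

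Suppose that $R$ has FFRT. Apply the Krull–Schmidt theorem over the completion at $R_+$. It gives a module $N=\bigoplus_{i\le e_0}M_i$ such that $\widehat{M_e}\in\operatorname{add}\widehat N$ for all $e$.

For $P=M_e$, the cokernel of (2.1) is graded and has zero completion, so it is zero. Thus $\mathrm{id}_{M_e}=\sum u_iv_i$, where $v_i:M_e\to N$ and $u_i:N\to M_e$ are nonzero homogeneous maps of opposite degrees. A nonzero homogeneous map in either direction has degree at least $-c$. Hence, in the category of graded modules,
$$M_e\in\operatorname{add}\bigoplus_{|j|\le c}N(j).$$
Passing to sheaves contradicts (1). ∎

## 4. Proof of Theorem B

A domain $R$ is *strongly F-regular* if for each $c\ne0$ there are $a\ge1$ and an $R$-linear map $\phi:F^a_*R\to R$ with $\phi(c)=1$. Such rings are F-split, normal and Cohen–Macaulay. The property passes to localizations and to their completions; see [HH].

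We use the following standard observation.

**Lemma 4.1.** *If $D_R$ is simple and $0\ne c\in R$, then $\delta(c)=1$ for some $\delta\in D_R$.*

*Proof.* The annihilator of the $D_R$-module $R/(D_R\cdot c)$ is a two-sided ideal containing $c$. So this module is zero. ∎

**Simplicity implies FFRT.** The module $F_*R$ is finitely generated of positive rank. So there is a nonzero $R$-linear map $\phi:F_*R\to R$. The operator $F\circ\phi:r\mapsto\phi(r)^p$ is a nonzero element of $D_R^{(1)}$.

If $D_R$ is simple, there are $e\ge0$ and $a_i,b_i\in D_R^{(e+1)}$ with
$$1=\sum_i(a_i\circ F)\circ(\phi\circ b_i).$$
For $r,z\in R$ we have
$$\phi b_i(r^{pq}z)=r^q\,\phi b_i(z),\qquad a_iF(r^qz)=r^{pq}\,a_iF(z).$$
So $\phi b_i:F^{e+1}_*R\to F^e_*R$ and $a_iF:F^e_*R\to F^{e+1}_*R$ are $R$-linear. Therefore $F^{e+1}_*R\in\operatorname{add}F^e_*R$, and $R$ has FFRT by Proposition 2.2.

**Simplicity and F-splitting imply strong F-regularity.** This is due to Smith [Sm]. Given $c\ne0$, take $\delta\in D_R^{(e)}$ with $\delta(c)=1$. Compose it with a splitting $F^e_*R\to R$.

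**The converse.** This is [SV, Theorem 4.2.1] for complete local and graded rings. We give an argument that works in general.

Suppose that $R$ is strongly F-regular with FFRT, and let $J\ne0$ be a two-sided ideal of $D_R$. A nonzero element $c\in J$ of least order commutes with $R$, so it belongs to $R$. Choose $\phi:F^a_*R\to R$ with $\phi(c)=1$. Then $\phi\circ c\circ F^a=\mathrm{id}_R$.

By Proposition 2.2, for some $e$ there are $R$-linear maps
$$v_i:F^{e+a}_*R\to F^e_*R,\qquad u_i:F^e_*R\to F^{e+a}_*R$$
with $\sum u_iv_i=1$. The operators $u_i\phi$ and $F^av_i$ belong to $D_R^{(e+a)}$. Hence
$$1=\sum_i(u_i\phi)\,c\,(F^av_i)\in J.$$
So $D_R$ is simple. ∎

## 5. Pure subrings

### 5.1. Proof of Theorem C

Fix a maximal ideal $\mathfrak m$ of $R$, and put $A=\widehat{R_\mathfrak m}$ and $d=\dim A$. By Proposition 2.2, it suffices to bound $\lambda_e(A)$ independently of $e$. We may assume that $d>0$.

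*Step 1: choosing a local ring of $S$.* By purity,
$$H^d_\mathfrak m(S)=H^d_\mathfrak m(R)\otimes_RS\ne0.$$
Let $\mathfrak n$ be a prime of $S$ that is minimal in the support of this module, and put $T=\widehat{S_\mathfrak n}$. Then $\mathfrak mS\subseteq\mathfrak n$, so there is a local map $A\to T$. The module $H^d_\mathfrak m(T)$ is nonzero. By minimality of $\mathfrak n$, each of its elements is killed by a power of $\mathfrak n$.

Since $S$ has FFRT, there is a finitely generated $T$-module $N$ with $F^e_*T\in\operatorname{add}N$ for all $e$.

*Step 2: the map $A\to T$ splits.* This argument comes from Hochster's theory of solid algebras [Ho]. Since $A$ is complete, the Matlis dual over $A$ of
$$H^d_\mathfrak m(T)=T\otimes_AH^d_\mathfrak m(A)$$
is $\operatorname{Hom}_A(T,\omega_A)$. So this Hom module is nonzero.

The canonical module $\omega_A$ embeds in $A$. Thus there is a nonzero $A$-linear map $\gamma:T\to A$. After precomposing with multiplication by an element of $T$, we may assume that $\gamma(1)=c\ne0$. Choose $\phi:F^a_*A\to A$ with $\phi(c)=1$. Then
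$$t\longmapsto\phi\big(\gamma(t^{p^a})\big)$$
is $A$-linear and sends $1$ to $1$.

Hence $F^e_*A$ is an $A$-module summand of $F^e_*T$. So $F^e_*A\in\operatorname{add}N$ in the category of all $A$-modules.

*Step 3: counting.* Fix a system of parameters $z_1,\dots,z_d$ of $A$. For an $A$-module $M$, use Čech classes to define
$$H(M)=\left\{\left[\frac{u}{z_1\cdots z_d}\right]:u\in M\right\}\subseteq H^d_\mathfrak m(M).$$
This is an additive functor.

The $T$-module $H(N)$ is a quotient of $N$, so it is finitely generated. It is a submodule of $N\otimes_TH^d_\mathfrak m(T)$, so it is $\mathfrak n$-power torsion. Thus it has finite length over $T$. Elements of $T$ act as $A$-linear endomorphisms of $N$, so $\ell_H(N)\le\operatorname{length}_TH(N)$.

The $A$-module $P=F^e_*A$ is maximal Cohen–Macaulay. Therefore $H(P)\cong P/(z_1,\dots,z_d)P$. This surjects onto $P/\mathfrak mP$ as an $\operatorname{End}(P)$-module. Lemma 2.1 now gives
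$$\lambda_e(A)\le\ell_H(P)\le\ell_H(N)\le\operatorname{length}_TH(N)<\infty.$$
The bound is independent of $e$, so $R$ has FFRT.

For the last assertion of the theorem, let $R$ be pure in a regular domain $S$. Then $S$ has FFRT, because each $F^e_*S$ is projective. It is also strongly F-regular.

Let $0\ne c\in R$. For some $a\ge1$, the map $S\to F^a_*S$ with $1\mapsto c$ splits. Hence the map $R\to F^a_*R$ with $1\mapsto c$ is pure. Its cokernel is finitely presented, so it splits. Thus $R$ is strongly F-regular. It has FFRT by what we just proved, and $D_R$ is simple by Theorem B. ∎

### 5.2. Proof of Theorem D(1)

Let $\beta:S\to R$ be a splitting, and let $0\ne c\in R$. By Lemma 4.1, there is $\delta\in D_S^{(e)}$ with $\delta(c)=1$. Let $\sigma:F^e_*R\to R$ be a Frobenius splitting. Then $\sigma\beta\delta|_R$ is an $R$-linear map $F^e_*R\to R$ sending $c$ to $1$. So $R$ is strongly F-regular.

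By Theorem B, $S$ has FFRT. By Theorem C, $R$ has FFRT. By Theorem B again, $D_R$ is simple. ∎

### 5.3. Proof of Theorem D(2)

Let $k$ be an algebraically closed field of any characteristic. We use Segre products that are not Cohen–Macaulay. Van den Bergh [VdB] showed that simplicity of $D_{R/k}$ forces $R$ to be Cohen–Macaulay; here we verify non-simplicity directly.

Let $B$ be a finitely generated $\mathbb N$-graded Cohen–Macaulay domain with $B_0=k$ and dimension $b\ge1$. Assume that
$$H^b_{B_+}(B)_j\ne0\quad\text{for some }j\ge0.\tag{5.1}$$
Grade $S=B[s,t]$ by $\deg s=\deg t=-1$, and put $R=S_0$. Then $R$ is a finitely generated domain and a direct summand of $S$.

Put $I=B_+S$, $J=(s,t)S$ and $\mathfrak m=I\cap R$. Then $\sqrt{\mathfrak mS}=I\cap J$. The ideal $I+J$ has depth $b+2$, so the Mayer–Vietoris sequence gives
$$H^b_\mathfrak m(R)=H^b_I(S)_0\oplus H^b_J(S)_0.$$
The module $H^b_J(S)=B\otimes_kH^b_{(s,t)}(k[s,t])$ vanishes in degrees less than two. Therefore
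$$H^b_\mathfrak m(R)=\bigoplus_{j\ge0}H^b_{B_+}(B)_j\otimes_k\operatorname{Sym}^j(ks\oplus kt).$$
This is nonzero and finite-dimensional. It is a $D_{R/k}$-module via the Čech complex. Its annihilator is a proper two-sided ideal containing a power of $\mathfrak m$. So $D_{R/k}$ is not simple.

It remains to choose $B$ satisfying (5.1) for which $D_{S/k}$ is simple.

*Characteristic $p$.* Put $n=2p+1$ and
$$B=k[x,y,z]/(z^p-x^n-y^n),\qquad\deg x=\deg y=p,\quad\deg z=n.$$
This graded surface is singular only at the origin, so $B$ is a normal domain. Hence $S$ and $R$ are normal. The top degree of $H^2_{B_+}(B)$ is
$$pn-n-2p=2p^2-3p-1>0,$$
so (5.1) holds.

The ring $S$ is free of rank $p$ over $P=k[x,y,s,t]$, and $S^{pq}\subseteq P^q\subseteq S^q$. Consequently
$$D_S=\bigcup_e\operatorname{End}_{P^q}(S)\cong\operatorname{Mat}_p(D_P).$$
This ring is simple, because $D_P$ is.

*Characteristic zero.* Take $B=k[z^2,z^3]$. The class of $z$ in $H^1_{B_+}(B)=k[z^{\pm1}]/B$ gives (5.1). The ring $D_{B/k}$ is Morita equivalent to the first Weyl algebra [SmSt], so it is simple. The Weyl algebra $D_{k[s,t]/k}$ is simple with center $k$. Hence
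$$D_{S/k}=D_{B/k}\otimes_kD_{k[s,t]/k}$$
is simple. ∎

## References

[At] M. F. Atiyah, *Vector bundles over an elliptic curve*, Proc. London Math. Soc. 7 (1957).

[BK] M. Brion and S. Kumar, *Frobenius Splitting Methods in Geometry and Representation Theory*, Birkhäuser, 2005.

[GL] W. Geigle and H. Lenzing, *A class of weighted projective curves arising in representation theory of finite dimensional algebras*, Lecture Notes in Math. 1273 (1987).

[Ha1] N. Hara, *A characterization of rational singularities in terms of injectivity of Frobenius maps*, Amer. J. Math. 120 (1998).

[Ha2] N. Hara, *Looking out for Frobenius summands on a blown-up surface of $\mathbb P^2$*, Illinois J. Math. 59 (2015).

[HH] M. Hochster and C. Huneke, *Tight closure and strong F-regularity*, Mém. Soc. Math. France 38 (1989).

[Ho] M. Hochster, *Solid closure*, Contemp. Math. 159 (1994).

[JNQ] J. Jeffries, L. Núñez-Betancourt and E. Quinlan-Gallego, *Bernstein–Sato theory for singular rings in positive characteristic*, arXiv, October 2021.

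[Ku] A. Kuznetsov, *Derived categories of quadric fibrations and intersections of quadrics*, Adv. Math. 218 (2008).

[LS] T. Levasseur and J. T. Stafford, *Rings of differential operators on classical rings of invariants*, Mem. Amer. Math. Soc. 412 (1989).

[M1] D. Mallory, *Homogeneous coordinate rings as direct summands of regular rings*, arXiv:2206.03621.

[M2] D. Mallory, *Finite F-representation type for homogeneous coordinate rings of non-Fano varieties*, Épijournal Géom. Algébrique 7 (2023), Article 21.

[M3] D. Mallory, *The tilting property for $F^e_*\mathcal O_X$ on Fano surfaces and threefolds*, arXiv:2405.14070.

[SiSw] A. K. Singh and I. Swanson, *Associated primes of local cohomology modules and of Frobenius powers*, Int. Math. Res. Not. (2004).

[Sm] K. E. Smith, *The D-module structure of F-split rings*, Math. Res. Lett. 2 (1995).

[SmSt] S. P. Smith and J. T. Stafford, *Differential operators on an affine curve*, Proc. London Math. Soc. 56 (1988).

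[SV] K. E. Smith and M. Van den Bergh, *Simplicity of rings of differential operators in prime characteristic*, Proc. London Math. Soc. 75 (1997), 32–62.

[Th] J. F. Thomsen, *Frobenius direct images of line bundles on toric varieties*, J. Algebra 226 (2000).

[TT] S. Takagi and R. Takahashi, *D-modules over rings with finite F-representation type*, Math. Res. Lett. 15 (2008).

[VdB] M. Van den Bergh, *Differential operators on semi-invariants for tori and weighted projective spaces*, Lecture Notes in Math. 1478 (1991).
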